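\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Sph}{\mathbb{S}^{d-1}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\newtheorem{thm}{Theorem}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nta}[thm]{Notation}

\begin{document}

\title{Level spacing and the Bethe--Sommerfeld property\\
of almost every periodic medium of low contrast}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider periodic operators $-\rho^{-1}\operatorname{div}a\nabla$ in dimension $d\ge3$
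whose coefficients are sufficiently smooth and close to constants. For every such $a$ and
almost every such $\rho$ we prove that the spectrum has only finitely many gaps. This is the
Bethe--Sommerfeld property for operators whose principal part varies, with no symmetry or
separation of variables. The proof shows that a gap at high energy forces nearly double Bloch
eigenvalues, and that these are almost surely rare.
\end{abstract}

{\bfseries Keywords:} Bethe--Sommerfeld conjecture, periodic elliptic operators, spectral
gaps, Minami estimate, KAM tori, quasimodes

\section{Periodic media and the Bethe--Sommerfeld property}

Scalar waves in a periodic medium are governed by the operator
\begin{equation}\label{model}
\cL=-\rho^{-1}\operatorname{div}a\nabla\quad\text{on }L^2(\RR^d,\rho\,dx).
\end{equation}
The density $\rho>0$ and the real positive definite matrix $a$ are periodic with respect to a
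lattice $\Gamma$. The spectrum of $\cL$ is a union of bands, and the gaps between them are the
squared frequencies at which no wave propagates. One says that $\cL$ has the
\emph{Bethe--Sommerfeld property} if there are finitely many gaps, i.e.\ if the spectrum
contains a half-line. We work with media of \emph{low contrast},
\begin{equation}\label{contrast}
\|a-I\|_{C^{r_0}}+\|\rho-1\|_{C^{r_0}}<\epsilon_0 .
\end{equation}

To say what ``almost every'' means we make the Fourier coefficients of $\rho$ random. Let
$\Gamma^*$ be the dual lattice and $\la m\ra=(1+|m|^2)^{1/2}$. A \emph{weight} is a function
\[
w(t)=t^{-r(t)},\quad t\ge1,\qquad r\text{ non-decreasing},\quad r\ge r_0+d+1,\quad
\lim_{t\to\infty}\frac{r(t^2)}{r(t)}=1 .
\]
The exponent may be constant, or it may tend slowly to infinity. By $\cW$ we denote the class
of periodic functions with Fourier coefficients $O(\la m\ra^{d+1}w(\la m\ra))$. For real
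$\rho_0\in\cW$ we put
\begin{equation}\label{random}
\rho_\omega(x)=\rho_0(x)+\sum_{m\in\Gamma^*}\omega_m\,w(\la m\ra)\,
\bigl(\cos(m\cdot x)+\sin(m\cdot x)\bigr).
\end{equation}
The $\omega_m$ are independent, and all have the same compactly supported probability density
$f\in W^{1,1}(\RR)$. Every realization $\rho_\omega$ is periodic and belongs to $\cW$.

\begin{thm}[Bethe--Sommerfeld property]\label{main}
Let $d\ge3$. There are $r_0=r_0(d)$ and $\epsilon_0=\epsilon_0(d,\Gamma)>0$ with the following
property. Let $w$ be a weight, and let $\rho_0$ and the entries of $a$ belong to $\cW$. Then
for almost every $\omega$ such that $(a,\rho_\omega)$ satisfies \eqref{contrast}, the spectrum
of $-\rho_\omega^{-1}\operatorname{div}a\nabla$ contains a half-line.
\end{thm}

If $(a,\rho_0)$ satisfies \eqref{contrast} and $f$ is supported close to $0$, then
\eqref{contrast} holds for all realizations. As $\Gamma$ is arbitrary, a linear change of
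coordinates replaces $I$ by any constant positive definite matrix.

\begin{rem}
Condition \eqref{contrast} does not make the problem perturbative at high energy. At energy
$\lambda^2$ the perturbation has size $\epsilon_0\lambda^2$, whereas the mean distance between
Bloch eigenvalues is of order $\lambda^{2-d}$. What \eqref{contrast} provides is that most of
the classical phase space is filled with invariant tori. We need no information on the
dynamics in the remaining part.
\end{rem}

Section \ref{s:gaps} contains a corollary, a survey of earlier work, and the reduction of
Theorem \ref{main} to a probabilistic and a deterministic proposition. The first is proved in
Section \ref{s:minami}, the second in Sections \ref{s:trunc} to \ref{s:sg}. The last section
comments on the scope of the method.

\section{Spectral gaps and level spacing}\label{s:gaps}

A Borel subset of a Banach space is \emph{shy} if some compactly supported probability measure
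vanishes on all its translates \cite{HSY}. This is the usual substitute for Lebesgue measure
zero in infinite dimensions.

\begin{cor}
Let $d\ge3$.
\begin{enumerate}
\item[(i)] Let $r\ge r_0$ be an integer and $a\in C^r$. The densities $\rho\in C^r$ for which
\eqref{contrast} holds and $\cL$ has infinitely many gaps form a shy subset of $C^r$.
\item[(ii)] Let $a,\rho_0\in C^\infty$ satisfy \eqref{contrast}. Then $\rho_0$ is a
$C^\infty$-limit of smooth densities for which $\cL$ has finitely many gaps.
\end{enumerate}
\end{cor}

For (i) take $w(t)=t^{-r-d-1}$. For (ii) let $r(t)\to\infty$ so slowly that $a,\rho_0\in\cW$,
and shrink the support of $f$ to $0$.

For Schr\"odinger operators $-\Delta+V$ in dimension $d\ge2$, the finiteness of the number of
gaps was predicted by Bethe and Sommerfeld in 1933. It was proved by Popov and Skriganov
\cite{PopovS} and Dahlberg and Trubowitz \cite{DT} for $d=2$, by Skriganov \cite{Skriganov} for
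$d=3$, by Helffer and Mohamed \cite{HM} for $d=4$, and by Parnovski \cite{Parnovski} for smooth
potentials in all dimensions; see also \cite{Karpeshina,Veliev}. The most general result is
that of Parnovski and Sobolev \cite{PS}. It covers magnetic potentials and pseudodifferential
perturbations, but their order must be strictly less than that of the unperturbed operator.

For classical waves the periodic coefficients sit in the principal part; see
\cite{Kuchment01,Kuchment16} for the question in this setting. High contrast opens gaps
\cite{FK}, and operators of the form \eqref{model} can have arbitrarily many
\cite{Khrabustovskyi}. The positive results known to us rely on separation of variables, as in
the work of Vorobets \cite{Vorobets} on two-dimensional photonic crystals with a nearly
constant separable dielectric function. We know of none for coefficients without special
structure in dimension $d\ge3$.

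\medskip
We now introduce the finite matrices with which we work. After a dilation, $\Gamma^*$ has
covolume one. Give $\TT=\RR^d/\Gamma$ the normalized measure, put $D=-i\nabla$, and let
\[
P_h(k)=h^2(D+k)\cdot a\,(D+k)-\rho\quad\text{on }L^2(\TT),\qquad k\in\RR^d,\ h>0 .
\]
By Floquet theory \cite{Kuchment16}, $h^{-2}\notin\sigma(\cL)$ if and only if all $P_h(k)$ are
invertible. In that case the number $N_0$ of negative eigenvalues of $P_h(k)$ does not depend
on $k$.

\begin{nta}\label{notation}
Given $h$, let $H$ be the power of $1/2$ with $H/2<h\le H$. Fix a basis $b_1,\dots,b_d$ of
$\Gamma^*$. Let $\Lambda=\{\sum n_ib_i:|n_i|\le q_H\}$, where $q_H$ is the least integer for
which $\Lambda$ contains all $n\in\Gamma^*$ with $|n|\le8/H$. Thus $|\Lambda|\le Ch^{-d}$. Let
$\Pi$ project onto the span of the $e^{in\cdot x}$, $n\in\Lambda$, and set
\[
M_h(k)=\Pi P_h(k)\Pi\big|_{\operatorname{ran}\Pi},\qquad
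K_h=[-b/h,b/h]^d,\quad b=d^{-1/2},
\]
\[
v=w(1/h)^{5/8},\qquad\delta=w(1/h)^{9/8}.
\]
Constants $C,c$ depend only on $d$ and $\Gamma$. Constants implicit in $O(\cdot)$ may depend on
everything except $h$. We take $r_0\ge100(d+1)$, and enlarge it once more in Section
\ref{s:quasi}.
\end{nta}

The definition of a weight gives $w(Ct^\alpha)=w(t)^{\alpha+o(1)}$ for $\alpha>0$, as well as
$w(1/h)\le h^{r_0}$ and $\log(1/\delta)=O(\log^2(1/h))$. For a periodic function $g$ let
$g^\flat$ be its Fourier series truncated to $|m|\le h^{-2/3}$. For $g\in\cW$ and small $h$,
\begin{equation}\label{scales}
\|g-g^\flat\|_\infty=O\bigl(h^{-2d-1}w(h^{-2/3})\bigr)\le hv,
\qquad v^2\le h^{12(d+1)}\delta,\qquad\delta\le hv .
\end{equation}
Our quasimodes will have accuracy $v$. The randomness separates eigenvalues only on the finer
scale $\delta$, so it is important that the errors enter through $v^2$.

Let $\mu(h)$ be the fraction of the volume of $K_h$ on which $M_h(k)$ has at least two
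eigenvalues in $[0,2\delta]$, counted with multiplicity.

\begin{prp}[Level spacing]\label{spacing}
For almost every $\omega$ such that $(a,\rho_\omega)$ satisfies \eqref{contrast} with
$\epsilon_0\le1/4$, we have $\mu(h)\le h$ for all sufficiently small $h$.
\end{prp}

\begin{prp}[Gaps force degeneracy]\label{force}
Let $d\ge3$. There are $r_0(d)$ and $\epsilon_0(d,\Gamma)>0$ such that the following holds for
every weight and all $a,\rho\in\cW$ satisfying \eqref{contrast}. If $h$ is sufficiently small
and $h^{-2}\notin\sigma(\cL)$, then $\mu(h)>h$.
\end{prp}

The two propositions together give Theorem \ref{main}.

\section{From Fourier modes to rank one perturbations}\label{s:minami}

We prove Proposition \ref{spacing} by means of Minami's estimate \cite{Minami}, in the form
valid for complex matrices \cite{GV,CGK}. If $A$ is a Hermitian $N\times N$ matrix and
$\zeta_1,\dots,\zeta_N$ are independent and uniform on $[0,\eta]$, then for every interval $I$
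\begin{equation}\label{minami}
\PP\{A-\diag\zeta\text{ has two or more eigenvalues in }I\}\le C\,(N|I|/\eta)^2 .
\end{equation}
The functions that multiply the $\omega_m$ in \eqref{random} change sign and act with high
rank. We therefore pass to linear combinations of the variables which act monotonically, and
pay for this with $\|f'\|_{L^1}$. This device is due to Veseli\'c \cite{Veselic}, who used it
for Wegner estimates. It was applied to Minami estimates in \cite{TV}.

Fix $H$. Let $y$ run through the $|\Lambda|$ points of $(2q_H+1)^{-1}\Gamma/\Gamma$, and put
\[
\phi_y(x)=|\Lambda|^{-1}\sum_{m\in\Lambda-\Lambda}e^{im\cdot(x-y)} .
\]
These functions are real. The matrix of $\Pi\phi_y\Pi$ has the entries
$|\Lambda|^{-1}e^{-i(n-n')\cdot y}$. It is the projection onto the unit vector
$(|\Lambda|^{-1/2}e^{-in\cdot y})_{n\in\Lambda}$, and these vectors form an orthonormal basis.
In this basis, adding $W_\zeta=\sum_y\zeta_y\phi_y$ to $\rho$ turns $M_h(k)$ into
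$M_h(k)-\diag\zeta$.

Let the $\zeta_y$ be uniform on $[0,\eta]$ and independent of each other and of $\omega$, where
\[
\eta=H^{d+3}\min_{m\in\Lambda-\Lambda}w(\la m\ra)=H^{d+3}w(1/H)^{1+o(1)} .
\]
The Fourier coefficients of $W_\zeta$ are at most $\eta$ in modulus. Hence
$\rho_\omega+W_\zeta=\rho_{\omega'}$, where $\omega'-\omega$ depends only on $\zeta$ and has at
most $CH^{-d}$ non-zero entries, each bounded by $2H^{d+3}$. Since
$\|f(\cdot-s)-f\|_{L^1}\le|s|\,\|f'\|_{L^1}$, the laws of $\omega$ and $\omega'$ differ by
$O(H^3)$ in total variation.

Put $\delta_H=w(1/H)^{9/8}$ and fix $k\in K_{H/2}$. Let $B_k$ be the set of $\omega$ such that
$\rho_\omega\ge3/4$ and, for some $h\in(H/2,H]$, the matrix $M_h(k)$ has two eigenvalues in
$[0,2\delta_H]$. We estimate the probability that $\omega'\in B_k$, given $\omega$. As
$W_\zeta$ is uniformly small, only $\rho_\omega\ge1/2$ matters.

Since $\|h\partial_hM_h(k)\|\le C$, we may restrict $h$ to a grid of mesh $H\delta_H$ if we
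enlarge the interval to $[-C\delta_H,C\delta_H]$. A grid point contributes only if the matrix
with $\zeta=0$ has an eigenvalue in $[-2\eta,2\eta]$. Each ordered eigenvalue $E(h)$ of that
matrix is non-decreasing. With $\psi$ a unit eigenvector, it satisfies
$hE'(h)=2(E+\la\psi,\rho_\omega\psi\ra)\ge1/2$ almost everywhere on $\{|E|\le1/4\}$. So at most
$C|\Lambda|\eta/\delta_H$ grid points contribute. By \eqref{minami},
\[
\PP(B_k)\le O(H^3)+C\,\frac{|\Lambda|\eta}{\delta_H}
\Bigl(\frac{|\Lambda|\delta_H}{\eta}\Bigr)^2
\le O(H^3)+CH^{-4d-3}w(1/H)^{1/8-o(1)}=O(H^3).
\]
Integrate over $k$ and apply Markov's inequality. Except with probability $O(H)$, the $k$ with
$\omega\in B_k$ fill a fraction at most $H^2$ of $K_{H/2}$. The Borel--Cantelli lemma now gives
$\mu(h)\le Ch^2$ for all small $h$. This proves Proposition \ref{spacing}.

\section{Bounds on the truncated operators}\label{s:trunc}

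The rest of the proof is deterministic. Suppose that Proposition \ref{force} fails for every
$\epsilon_0$. For large $j$ put $\gamma=1/j$, and choose $\epsilon\le\gamma^2$ below the
threshold of the KAM theorem quoted in Section \ref{s:quasi}. Then there are a weight, a medium
of contrast less than $\epsilon$, and arbitrarily small $h$ with
\begin{equation}\label{assume}
h^{-2}\notin\sigma(\cL),\qquad\mu(h)\le h .
\end{equation}
We choose such an $h$, as small in terms of $j$ and the medium as the estimates below require.
The index $j$ is suppressed, and from now on $o(1)$ refers to $j\to\infty$. We write $M(k)$ for
$M_h(k)$ and $E_1(k)\le E_2(k)\le\dots$ for its eigenvalues.

\begin{lem}\label{trunc}
For $k\in K_h$ we have $E_{N_0}(k)<\delta$ and $E_{N_0+1}(k)>0$.
\end{lem}

\begin{proof}
The second inequality is the min-max principle. For the first, let $\xi=h(D+k)$,
$\|u\|_1=\|\la\xi\ra u\|$ and $P=P_h(k)$. Take a unit eigenfunction $u$ of $P$ with eigenvalue
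$E<0$. Then $\|u\|_1\le C$ and
\[
(|\xi|^2-1-E)u=-\xi\cdot(a-I)\xi u+(\rho-1)u .
\]
On $|\xi|\ge2$ the multiplier on the left is at least $\la\xi\ra^2/2$. Multiplication by
$a^\flat$ or $\rho^\flat$ shifts $\xi$ by at most $h^{1/3}$. So by \eqref{scales} the tail
$\tau(s)=\|1_{|\xi|\ge s}u\|_1$ satisfies
\[
\tau(s)\le C\epsilon\,\tau(s-h^{1/3})+Cv\qquad(s\ge2).
\]
Iteration gives $\tau(3)\le Cv$, and hence $\|(1-\Pi)u\|_1\le Cv$.

The negative spectral subspace of $P$ has dimension $N_0\le Ch^{-d}$. For any unit vector $u$
in it, $(1-\Pi)u$ and $(1-\Pi)Pu$ are therefore at most $Ch^{-d/2}v$ in the norm $\|\cdot\|_1$.
It follows that
\[
\la\Pi u,P\Pi u\ra=\la u,Pu\ra-2\operatorname{Re}\la(1-\Pi)u,(1-\Pi)Pu\ra
+\la(1-\Pi)u,P(1-\Pi)u\ra\le Ch^{-d}v^2 .
\]
This is less than $\delta\|\Pi u\|^2$, and min-max applies.
\end{proof}

\begin{lem}\label{window}
For $k\in K_h$ and $s\ge h^{1/2}$, the matrix $M(k)$ has at most $Csh^{-d}$ eigenvalues in
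$[-s,s]$.
\end{lem}

\begin{proof}
Take a trigonometric polynomial $g$ with frequencies at most $h^{-1/2}$, with $\|g\|=1$ and
$\int|g(x)|^2\dist(x,\Gamma)^2dx\le Ch$. The functions
$g_{y,n}(x)=g(x-y)e^{in\cdot x}$ satisfy
$\sum_n\int_\TT|g_{y,n}\ra\la g_{y,n}|\,dy=1$. So the number to be estimated is
\[
\sum_n\int_\TT\|1_{[-s,s]}(M(k))\,\Pi g_{y,n}\|^2\,dy .
\]
Apart from $Ch^{1/2-d}$ values of $n$, either $\Pi g_{y,n}=0$ or $\Pi g_{y,n}=g_{y,n}$. In the
second case $\|(M(k)-p)g_{y,n}\|\le Ch^{1/2}$, where $p=h^2(n+k)\cdot a(y)(n+k)-\rho(y)$. The
integrand is then at most $Ch/p^2$ if $|p|\ge2s$. For each $y$ and each $s'\ge h^{1/2}$, at most
$Cs'h^{-d}$ of these $n$ have $|p|\le s'$. Sum over dyadic values of $s'$.
\end{proof}

Put $\Delta_z(k)=\dist(z,\sigma(M(k)))$. For fixed $k$ and $z$ uniform in $[\delta,2\delta]$,
the event $\Delta_z(k)<s\delta$ has probability at most $Cs\,h^{-d}$. By Fubini's theorem we
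can fix $z\in[\delta,2\delta]$ such that
\begin{equation}\label{wegner}
\frac{|\{k\in K_h:\Delta_z(k)<\delta h^{4d+4}\}|}{|K_h|}\le Ch^{3d+4},\qquad
\frac1{|K_h|}\int_{K_h}\log_+\frac1{\Delta_z(k)}\,dk=O\Bigl(\log^2\frac1h\Bigr).
\end{equation}
Let $\cN(k)$ be the number of eigenvalues of $M(k)$ in $(-\infty,z]$. Lemma \ref{trunc} and
\eqref{assume} imply
\begin{equation}\label{two}
\cN(k)\in\{N_0,N_0+1\}\quad\text{outside a fraction $h$ of }K_h .
\end{equation}
We shall contradict \eqref{two} by locating almost all jumps of $\cN$.

\section{Quasimodes and Fermi sheets}\label{s:quasi}

Let $\cD$ be the set of $\nu\in\Sph$ with $|\nu_i|\ge\gamma$ for all $i$ and
$|\nu\cdot m|\ge\gamma|m|^{-d}$ for all $m\in\Gamma^*\setminus\{0\}$. Its complement has measure
at most $C\gamma$.

We use the KAM theorem for finitely differentiable Hamiltonians \cite{Poeschel,Salamon},
applied to $\xi\cdot a\xi/\rho$, with the torus rescaled to energy one by homogeneity. It says
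the following. \emph{For each $r_1$ there is an $r_0$ such that, if the contrast in $C^{r_0}$
is small enough in terms of $\gamma$, then for every $\nu\in\cD$ there are a diffeomorphism
$\varphi(y)=y+(\text{periodic})$, a function $S(x)=\mathbf c\cdot x+(\text{periodic})$ and a
vector $\theta$ parallel to $\nu$ with}
\begin{equation}\label{kam}
\nabla S\cdot a\nabla S=\rho,\qquad
(2\rho^{-1}a\nabla S)\circ\varphi=\varphi'\,\theta,\qquad
\|\varphi-\mathrm{id}\|_{C^1}+\|\nabla S-\nu\|_\infty+|\theta-2\nu|\le\gamma^2 .
\end{equation}
\emph{The periodic parts are bounded in $C^{r_1}$, uniformly in $\nu$.} The next proof uses a
number $r_1$ of derivatives that depends only on $d$. This fixes $r_0$.

Quasimodes on invariant tori are classical \cite{CdV,Lazutkin}. The usual expansion loses
several derivatives for each power of $h$, and does not reach the accuracy $v$. We use it only
to a fixed order. After that we continue with a non-resonant perturbation series of the kind
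known for Schr\"odinger operators \cite{FKT,Karpeshina}. Put $L=\log(1/h)$ and $T=h^{-3/4}$.

\begin{lem}\label{quasi}
For each $\nu\in\cD$ there is a real polynomial $Z$ on $\RR^d$ with
\begin{equation}\label{Z}
Z(0)=O(h^2),\quad\nabla Z(0)=\theta+O(h^2),\quad
|\nabla^2Z-2I|\le C\gamma^2\ \text{ on }\{|\xi|\le5hT\}
\end{equation}
and with the following property. Suppose that $|\kappa|\le L^2$, $Z(h\kappa)=0$ and
\begin{equation}\label{nonres}
|Z(h(\kappa+n))|\ge h^{d+3}\qquad\text{for }n\in\Gamma^*,\ 0<|n|\le2T .
\end{equation}
Let $k\in K_h\cap(\mathbf c/h+\kappa+\Gamma^*)$, and let $e$ be a coordinate vector. Then there
are $|s|\le h^{d+3}$ and a unit vector $u$ such that
\begin{equation}\label{mode}
\|(M(k+se)-z)u\|\le v,\qquad\frac{\la u,\partial_eM(k+se)u\ra}{\nu\cdot e}\ge h .
\end{equation}
\end{lem}

\begin{proof}
All bounds are uniform in $\nu\in\cD$ and in $\kappa$. Let $N=d+5$.

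\emph{Step 1: straightening the torus.} Replace $a,\rho$ and the periodic parts of
$\varphi,S$ by their truncations $(\cdot)^\flat$. If $r_1$ and $r_0$ are large, this changes
them by $O(h^N)$ in any $C^l$ norm that was fixed beforehand. With the truncated data define
\[
(Ug)(x)=e^{iS(x)/h}\rho(x)^{-1/2}\,|\det(\varphi^{-1})'(x)|^{1/2}\,g(\varphi^{-1}(x)).
\]
This maps Bloch functions with quasimomentum $\kappa$ to Bloch functions with quasimomentum
$\mathbf c/h+\kappa$. With $\tilde S=S\circ\varphi$ and
$A=(\varphi')^{-1}\,((a/\rho)\circ\varphi)\,(\varphi')^{-\top}$ we obtain from \eqref{kam}
\[
U^{-1}(h^2\cL^\flat-1)U=(hD+\nabla\tilde S)\cdot A(hD+\nabla\tilde S)+h^2V-1=Q_0+Q_1,
\]
\[
Q_0=\theta\cdot hD+hD\cdot A\,hD+h^2V .
\]
Here $V$ is real, $|A-I|\le C\gamma^2$, and $Q_1$ is symmetric and of first order in $hD$, with
coefficients $O(h^N)$. The coefficients have any prescribed fixed number of bounded
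derivatives, and their derivatives of every order $l$ are $O(h^{-2l/3})$. Up to an error
$O(h^\infty)$ we may therefore take them to be trigonometric polynomials with frequencies at
most $h^{-7/10}$.

\emph{Step 2: normal form.} Give the operator $h^lg(y)(hD)^\alpha$ the degree $l+|\alpha|$. The
bracket $\frac ih[\cdot,\cdot]$ of operators of degrees $p$ and $p'$ has degree $p+p'-1$. Let
$J=4N$. We choose a symmetric operator $B=B_2+\dots+B_J$, with $B_p$ of degree $p$, such that
formally
\[
\exp\bigl(\tfrac ih\operatorname{ad}B\bigr)Q_0=Z(hD)+\text{terms of degree}>J .
\]
This is possible because $\frac ih[B_p,\theta\cdot hD]$ is obtained by applying
$-\theta\cdot\nabla$ to the coefficients of $B_p$. As $\nu$ is Diophantine, $B_p$ can be chosen
to remove everything of degree $p$ except the mean values of the coefficients. Symmetry is
preserved, and each step loses a bounded number of derivatives. The coefficients of $B$ have
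frequencies $O(h^{-7/10})$ and are bounded in $C^{d+2}$. The part of $Z$ of degree at most two
is $\theta\cdot\xi+\xi\cdot\bar A\xi+h^2\bar V$, where bars denote means. This gives \eqref{Z}.

Now let $Q=Q_0+Q_1$ and $B$ denote the compressions to the span of the $e^{i(n+\kappa)\cdot y}$
with $|n|\le4T$. On this space $hD=O(h^{1/4})$. Call a matrix \emph{short} if its entries are
bounded by a fixed power of $1/h$ times $\exp(-c'h^{7/10}|n-n'|)$ for some $c'>0$. Finite
products of short matrices are short. For $|\sigma|\le h^{7/10}$, Schur's test gives
\[
h^{-1}\|e^{\sigma\cdot n}Be^{-\sigma\cdot n}-B\|=O(h^{-1}\,h^{7/10}\,h^{1/2})\le1 .
\]
Hence $e^{itB/h}$ is short for $|t|\le1$, and so is
\[
R=e^{iB/h}Qe^{-iB/h}-\diag Z(h(n+\kappa)).
\]
Expand $e^{itB/h}Q_0e^{-itB/h}$ by Taylor's formula, with the $J$-fold commutator in the
remainder. On vectors supported in $|n|\le\frac72T$, the commutators of the compressions agree
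with those of the differential operators. Terms of degree above $J$ are $O(h^N)$ there. Since
$e^{-itB/h}$ is short, we conclude that $R=O(h^N)$ on vectors supported in $|n|\le3T$.

\emph{Step 3: perturbation series.} Replace $\kappa$ by $\kappa+se$ with $|s|\le h^{d+3}$, and
restrict $\diag Z+R$ to $|n|\le2T$. The entry of $\diag Z$ at $n=0$ is $O(h^{d+4})$. By
\eqref{nonres} all the others are at least $h^{d+3}/2$ in modulus. So there is a simple
eigenvalue $E(s)=Z(h(\kappa+se))+O(h^{d+5})$, which is continuous in $s$. It changes sign on
$|s|\le h^{d+3}$, because $|\theta\cdot e|\ge\gamma$. Choose $s$ with $E(s)=0$.

The eigenvector is $g=\sum_{l\ge0}X^l\mathbf e_0$, where $\mathbf e_0$ is the basis vector at
$n=0$ and $X=-(\diag Z)^{-1}1_{n\ne0}R$. The matrix $X$ is short and has norm $O(h^2)$. Each
fixed term of the series is $O(h^\infty)$ on $|n|>T$, so the same holds for $g$. The cut-offs
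at $2T$ and $4T$ therefore cause only errors $O(h^\infty)$. The Bloch function
$u_1=Ue^{-iB/h}g$ has norm close to one and satisfies $(h^2\cL^\flat-1)u_1=O(h^\infty)$.

\emph{Step 4: return to $M$.} We have $u_1=e^{iS/h}g_1$ with
$\|\partial^\alpha g_1\|=O(h^{-3|\alpha|/4})$. Integration by parts shows that the Fourier
coefficients of $u_1$ at frequencies $|\xi|\ge2/h$ are $O(|\xi|^{-\infty})$. Let $u$ be the
normalization of $\Pi(e^{-i(k+se)\cdot x}u_1)$. By \eqref{scales}, restoring the original $a$
and $\rho$ and subtracting $z$ cause an error of at most $Chv$. This gives the first part of
\eqref{mode}. Finally $hDu_1=(\nabla S)u_1+O(h^{1/4})$, so
$|\la u,\partial_eM\,u\ra-2h\,\nu\cdot e|\le C\gamma^2h$. This gives the second part.
\end{proof}

Divide the faces of $[-1,1]^d$ into cubes of side comparable to $hL$. Shrink each by the factor
$1-\gamma$ and project it radially to $\Sph$. Keep those of the resulting cells $C_i$ which meet
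$\cD$. They cover all but measure $C\gamma$ of the sphere. Choose $\nu^i\in C_i\cap\cD$, with
the corresponding $\mathbf c_i$ and $Z_i$, and put
\[
\hat S_i=\{\mathbf c_i/h+\kappa:\ Z_i(h\kappa)=0,\ |\kappa|\le5T\}.
\]
We orient this hypersurface by the unit normal $\nu(q)$ in the direction of $\nabla Z_i$. By
\eqref{Z} its principal curvatures are $h(1+o(1))$. The \emph{sheet} $S_i$ is the part of
$\hat S_i$ on which $\nu(q)\in C_i$. It lies in $|\kappa|\le CL$. The translates $S_i+n$,
$n\in\Gamma^*$, are called sheets as well. With $\ell=h^{d-1}$ we have
\begin{equation}\label{area}
\ell\sum_i\int_{S_i}g(\nu(q))\,dq\longrightarrow\int_{\Sph}g(\nu)\,d\nu
\qquad\text{for }g\in C(\Sph).
\end{equation}
So $\ell$ is the order of the mean distance between sheets.

Let $\psi_{ii'}$ be the distance from $C_i$ to $C_{i'}\cup(-C_{i'})$, and define
\[
I(\psi,s)=\sum_{\substack{i,i',n:\ (i',n)\ne(i,0)\\ \psi_{ii'}\le\psi}}
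\operatorname{area}\{q\in S_i:\dist(q,S_{i'}+n)\le s\}.
\]
Estimates for such intersections are also central in \cite{Parnovski,PS}.

\begin{lem}\label{pairs}
For fixed $\psi,R>0$ and $s\le R\ell$ we have
$\ell\,I(\psi,s)\le C\psi^{d-1}s/\ell+o(1)$. The points of the $S_i$ at which \eqref{nonres}
fails have total area $o(1/\ell)$.
\end{lem}

\begin{proof}
First let $\psi_{ii'}\ge C_0hL$, with $C_0$ large. Then the two sheets are transversal, at an
angle comparable to $\psi_{ii'}$, and each $n$ contributes at most $CL^{d-2}s/\psi_{ii'}$. The
set $S_i-S_{i'}$ lies in a box with $d-1$ sides $CL$ and one side $CL\psi_{ii'}$. So at most
$CL^{d-1}(L\psi_{ii'}+1)$ values of $n$ occur. Summing over the cells gives
$Cs\ell^{-2}(\psi^{d-1}+1/L)$. Here we used that the inverse of the angle is integrable on
$\Sph$, since $d\ge3$.

For each $i$ there remain at most $CL^d$ pairs $(i',n)$. Write both surfaces as graphs over the
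hyperplane orthogonal to $\nu^i$, and let $g$ be the difference of the two functions. We need
the measure of the points where $|g|\le Cs$, in a ball of radius $CL$.

If the normals are nearly opposite, $\nabla^2g$ is definite and of size $h$. The measure is
then at most $CL^{d-2}(s/h)^{1/2}$.

If the normals are nearly equal, then $|\nabla g|\ge ch$ at the points to be counted. For
$i\ne i'$ this holds because the cells are $c\gamma hL$ apart. For $i=i'$ it holds because
$n\ne0$ and the curvatures are at least $h/2$. Since $|\nabla^2g|\le Ch$, a covering by balls
of small fixed radius bounds the measure by $CL^{d-1}s/h$.

As $s\le Rh^2$, these remaining pairs contribute at most $CL^d(Rh)^{1/2}=o(1)$ to $\ell I$.

Finally, if \eqref{nonres} fails at $q\in S_i$ for some $n$, then $q+n$ is within $Ch^{d+2}$ of
$\hat S_i$. By the case of nearly equal normals, such $q$ have area at most $CL^{d-1}h^{d+1}$.
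There are fewer than $h^{-d}$ values of $n$, and $S_i$ has area at least $cL^{d-1}$.
\end{proof}

\section{From quasimodes to eigenvalue crossings}\label{s:cross}

A quasimode does not by itself make an eigenvalue cross the level $z$, because the crossing may
be avoided. We show that each quasimode accounts for at least one complex zero of
$\det(M(k)-z)$, and that there are hardly more zeros than quasimodes. Most of the zeros are
then forced to be real.

Fix a coordinate direction, say $e_1$. A \emph{line} is a segment
$\{(t,k'):|t|\le b/h\}\subset K_h$, and averages over lines are taken with respect to $k'$. On
a line put $A(t)=M(t,k')-z$. This is a matrix polynomial, and $\|A(t)\|\le C$ for complex
$|t|\le2/h$. A \emph{zero} is a zero of $\det A$, counted with multiplicity. Let
$\Theta=\delta^{-1}h^{-4d-4}$. A line is \emph{good} if $\|A(t)^{-1}\|\le\Theta$ outside a set
of length $h^{3d+2}$. By \eqref{wegner} all but a fraction $Ch$ of the lines are good.

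\begin{lem}\label{cross}
Let $t_0$ lie on a good line, at distance at least $1$ from its ends. Suppose that a unit
vector $u$ satisfies $\|A(t_0)u\|\le v$ and $|\la u,A'(t_0)u\ra|\ge\gamma h$. Then the disc
$|t-t_0|<h^d$ contains a zero. If it contains only one, this zero is real, and an eigenvalue of
$A$ crosses $0$ there with a non-zero slope of the same sign as $\la u,A'(t_0)u\ra$.
\end{lem}

\begin{proof}
Assume that the disc contains at most one zero. If there is none, put $p(t)=1$. If there is
one, call it $t_1$ and put $p(t)=(t-t_1)/h^d$. It is real, because $\det A$ is a real
polynomial. The function $F=pA^{-1}$ is holomorphic in the disc.

The function $\log|\det A/p|$ is harmonic in the disc. It is at most $C|\Lambda|$, by the
maximum principle on the disc of twice the radius. At a real point near $t_0$ it is at least
$-C|\Lambda|\log\Theta$. Harnack's inequality and Cramer's rule give
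$\log\|F\|\le C|\Lambda|\log\Theta$ on $|t-t_0|\le h^d/2$. Hence the Taylor polynomial of $F$ of
degree $m=\lfloor h^{-d-1}\rfloor$ approximates $F$, $F'$ and $F''$ to within $1$ on
$I=[t_0-h^d/4,t_0+h^d/4]$.

This polynomial is bounded by $3\Theta$ on $I$, outside a fraction $2h^{2d+2}\le2m^{-2}$ of
$I$. We apply two classical inequalities to its matrix elements \cite{BE}. By Remez's
inequality, omitting a fraction $s\le1/2$ of $I$ lowers the supremum of a polynomial of degree
$m$ by a factor at most $e^{Cm\sqrt s}$. By Markov's inequality, differentiation raises it by a
factor at most $2m^2/|I|$. Thus
\[
\|F^{(l)}\|\le C\Theta\,(m^2h^{-d})^l\quad\text{on }I,\qquad l=0,1,2 .
\]

Moving $t_0$ by an arbitrarily small amount, we may assume that $A(t_0)$ is invertible. Put
$y=A(t_0)u$. Then
\begin{equation}\label{identity}
\la u,A'(t_0)u\ra=-\la y,(A^{-1})'(t_0)\,y\ra ,
\end{equation}
which is quadratic in the error $y$. By \eqref{scales},
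$v^2\Theta m^4h^{-d}\le h^{-9d-8}v^2/\delta\le h^2$. If $I$ contains no zero, the right side of
\eqref{identity} is thus at most $Ch^2$ in modulus, contrary to the hypothesis.

So $t_1$ exists and lies in $I$. As it is a simple zero, exactly one eigenvalue $E(t)$ of
$A(t)$ vanishes at $t_1$, and $E'(t_1)\ne0$. Let $\psi$ be its unit eigenvector at $t_1$. Then
\[
A(t)^{-1}=\frac{|\psi\ra\la\psi|}{E'(t_1)(t-t_1)}+h^d\,\frac{F(t)-F(t_1)}{t-t_1},
\]
and the derivative of the last term is at most $C\Theta m^4h^{-d}$ on $I$. By \eqref{identity},
\[
\Bigl|\la u,A'(t_0)u\ra-\frac{|\la\psi,y\ra|^2}{E'(t_1)(t_0-t_1)^2}\Bigr|\le Ch^2 ,
\]
which determines the sign of $E'(t_1)$.
\end{proof}

Next we count the zeros by Jensen's formula. This parallels the use of subharmonicity in a
complex phase for quasi-periodic operators \cite{Herman,Avila}. Let $\chi_0(x)=\cos(\pi x/2b)$
for $|x|\le b$ and $\chi_0(x)=0$ otherwise, and put
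\[
\alpha=\int_{\Sph}|\nu_1|\,d\nu\ \int\chi_0(x)\,dx .
\]

\begin{lem}\label{jensen}
The average over lines of $h^d\sum\chi_0(h\operatorname{Re}t)$, where the sum runs over the
zeros with $|\operatorname{Im}t|\le h^d$, is at most $\alpha+o(1)$.
\end{lem}

\begin{proof}
Let $\Omega$ be the convex hull of $h\Lambda$. For complex $|\tau|\le2$ we compare
\[
U(\tau)=h^d\log|\det A(\tau/h)|\quad\text{with}\quad
U_0(\tau)=\int_\Omega\log\bigl|(\xi_1+\tau)^2+|\xi'+hk'|^2-1\bigr|\,d\xi .
\]
The matrix $A(\tau/h)$ is within $C\epsilon$ in norm of the diagonal matrix with entries
$(hn_1+\tau)^2+h^2|n'+k'|^2-1$. Comparing singular values, and then a Riemann sum with its
integral, we find $U\le U_0+o(1)$ uniformly.

For real $|\tau|\le b$ put $k=(\tau/h,k')$. The same comparison gives
\[
h^d\sum_l\log\max(|E_l(k)-z|,\sqrt\epsilon)\ge U_0(\tau)-o(1).
\]
By Lemma \ref{window}, the left side exceeds $U(\tau)$ by at most
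$C\sqrt\epsilon+Ch^{1/2}\log_+(1/\Delta_z(k))$. So by \eqref{wegner} the average over lines of
$\int_{-b}^b(U_0-U)_+\,dx$ is $o(1)$.

Fix a small $\beta>0$. On the rectangle $|x|\le b$, $|y|\le\beta$ let
\[
\chi(x+iy)=\chi_0(x)\,\frac{\sinh(\pi(\beta-|y|)/2b)}{\sinh(\pi\beta/2b)},
\]
and put $\chi=0$ elsewhere. The Laplacian of $\chi$ is a positive measure on the boundary of the
rectangle, minus a positive measure with bounded density on $[-b,b]$. Hence the average of
$\int(U-U_0)\Delta\chi$ is at most $o(1)$.

Now $\frac1{2\pi}\int U\Delta\chi=h^d\sum\chi(ht)$, summed over all zeros. Likewise
$\frac1{2\pi}\int U_0\Delta\chi$ is the integral over $\Omega$ of the sum of $\chi$ at the two
roots $-\xi_1\pm(1-|\xi'+hk'|^2)^{1/2}$. The real roots contribute $\alpha$, because
$\int_{\Sph}|\nu_1|\,d\nu$ is twice the volume of the unit ball in $\RR^{d-1}$. The non-real
roots contribute at most $C\beta^2$. Finally $\chi\ge0$, and
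$\chi(ht)\ge(1-o(1))\chi_0(h\operatorname{Re}t)$ for $|\operatorname{Im}t|\le h^d$. Let
$\beta\to0$.
\end{proof}

The intersections of a line with the sheets are called \emph{marked points}. A marked point
and a zero are \emph{matched} if three conditions hold. Their distance is less than $2h^d$. No
other marked point lies within $4h^d$ of the given one. The zero is real and simple, and the
slope of the eigenvalue there has the sign of $\nu_1$, where $\nu$ is the normal of the sheet.

\begin{prp}\label{match}
In the range $|t|\le2b/(3h)$ the marked points and the real zeros are matched one to one, apart
from exceptions whose average number per line is $o(h^{-d})$.
\end{prp}

\begin{proof}
By \eqref{area} and periodicity, the average of $h^d\sum\chi_0(ht)$ over the marked points is
$\alpha+o(1)$. Discard the marked points which lie on a line that is not good, or within $2$ of
its ends, or within $4h^d$ of another marked point, or at which \eqref{nonres} fails. By Lemma
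\ref{pairs}, only $o(h^{-d})$ points per line are discarded on average.

Lemmas \ref{quasi} and \ref{cross} attach to each remaining point a disc of radius $h^d$ which
contains a zero. These discs are disjoint. One zero from each disc already contributes
$\alpha-o(1)$ to the average in Lemma \ref{jensen}. All other zeros with
$|\operatorname{Im}t|\le h^d$ therefore contribute $o(1)$. Since $\chi_0$ is bounded below near
$[-2b/3,2b/3]$, their average number in our range is $o(h^{-d})$. In particular all but
$o(h^{-d})$ of the discs contain exactly one zero, and the second part of Lemma \ref{cross}
applies to them.
\end{proof}

The same proposition holds in each coordinate direction.

\section{Intersections of the sheets}\label{s:sg}

By Proposition \ref{match}, $\cN$ drops by one across a typical piece of a sheet and has hardly
any other jumps. Where exactly two sheets cross, it should take three values. It remains to
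exclude that a third sheet passes through every such crossing. We do this by magnifying the
picture.

Choose $k$ uniformly in $\frac12K_h$. Let $\Xi_j$ be the point process on $\Sph\times\RR$ which
has an atom at $(\nu(q),p)$ for each point $q$ of a sheet with $q-k=\ell p\,\nu(q)$ and
$|p|\le L$. We identify $(\nu,p)$ with the oriented hyperplane $\{x:x\cdot\nu=p\}$.

By \eqref{area} the mean measure of $\Xi_j$ converges locally to $d\nu\,dp$. Consider the
ordered pairs of different atoms with $|p|,|p'|<R$ and $\min_\pm|\nu\pm\nu'|<\psi$. By Lemma
\ref{pairs} their expected number is at most
\begin{equation}\label{second}
CR\,\ell\,I(\psi,2R\ell)\le CR^2\psi^{d-1}+o(1).
\end{equation}
In particular the second moments are locally bounded. So a subsequence converges in law to a
locally finite process $\Xi$ with mean measure $d\nu\,dp$, and $\Xi$ satisfies the bound
\eqref{second} without the term $o(1)$. It has the following three properties.

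\medskip
\emph{(a) Almost surely no two of its hyperplanes are parallel or equal.} Let $\psi\to0$ in
\eqref{second}.

\medskip
\emph{(b) With positive probability three of its normals are linearly independent.} Otherwise
the normals lie almost surely on a great circle. Among $X$ points of a great circle, at least
$c\psi X^2-X$ ordered pairs are closer than $\psi$. Apply this to the atoms with $|p|<R$, whose
expected number is $2R|\Sph|$. We obtain $c\psi R^2-CR\le CR^2\psi^{d-1}$. Since $d\ge3$, this
is false for small $\psi$ and large $R$.

\medskip
\emph{(c) Almost surely, for all $x,x'\in\mathbb Q^d$,}
\begin{equation}\label{sum}
\Bigl|\sum_{(\nu,p)\in\Xi}\bigl(1_{\{x'\cdot\nu>p\}}-1_{\{x\cdot\nu>p\}}\bigr)\Bigr|\le1 .
\end{equation}
To see this, join $k+\ell x$ to $k+\ell x'$ by $d$ segments parallel to the axes. They lie in a
ball of radius $R\ell$ around $k$, with $R$ fixed. A line has length $2b/h$, so the expected
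number of exceptions to Proposition \ref{match} on these segments is
$o(h^{-d})\,h\ell=o(1)$. The probability that a marked point lies within $2h^d$ of an end of a
segment is at most $Ch$. Hence, with probability $1-o(1)$, the difference
$\cN(k+\ell x)-\cN(k+\ell x')$ is the signed number of sheets crossed by the path. By
\eqref{two} it is at most one in modulus, again with probability $1-o(1)$.

The ball meets the edge of a sheet with probability at most $CR^2\ell$. If it does not, the
sheets in the ball, magnified by $1/\ell$, are within $o(1)$ of the corresponding hyperplanes
of $\Xi_j$. So \eqref{sum} holds for $\Xi_j$ with probability $1-o(1)$. Almost surely no
hyperplane of $\Xi$ contains $x$ or $x'$, and \eqref{sum} passes to the limit.

\medskip
Take a realization of $\Xi$ with all three properties. Let $F$ be the intersection of three
hyperplanes with independent normals. Finitely many hyperplanes of $\Xi$ contain $F$. By (a)
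their normals define distinct points of a real projective plane, and these points are not
collinear. The Sylvester--Gallai theorem \cite{AZ} states that some line contains exactly two
points of any such finite set. Let $H_1,H_2$ be the two corresponding hyperplanes.

A third hyperplane containing $H_1\cap H_2$ would contain $F$ and give a third point on that
line, so there is none. Consequently some point of $H_1\cap H_2$ has a neighbourhood which
meets no other hyperplane. In this neighbourhood choose a rational $x$ on the negative side of
both $H_1$ and $H_2$, and a rational $x'$ on the positive side of both. The sum in \eqref{sum}
then equals $2$. This contradiction proves Proposition \ref{force}, and with it Theorem
\ref{main}.

\section{Scope of the method}

\begin{rem}[Every medium of low contrast]
Proposition \ref{force} involves no randomness, and it bounds the gaps of the exceptional media
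as well. If $h^{-2}$ lies in a high gap, it gives a $k$ with $E_{N_0+1}(k)\le2\delta$, or else
one of the first $N_0$ eigenvalues of $M(k)$ is non-negative for many $k$. The proof shows that
the first alternative always occurs, since it uses $\mu(h)\le h$ only through \eqref{two}. By
min-max, the $(N_0+1)$-st band of $\cL$ then begins below $(1+4\delta)h^{-2}$. So a gap with
large lower edge $\lambda^2$ has length at most $4\lambda^2w(\lambda)^{9/8}$.
\end{rem}

\begin{rem}[What is not covered]
We do not prove that the exceptional set in Theorem \ref{main} is empty. Low contrast is needed
because the count in Section \ref{s:cross} requires invariant tori in almost all directions.
The assumption $d\ge3$ enters in Lemma \ref{pairs} and in Section \ref{s:sg}. Finally, Section
\ref{s:minami} varies $\rho$ with $a$ fixed. It therefore gives no almost sure statement within
the class of Laplace--Beltrami operators, although Proposition \ref{force} applies to them.
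\end{rem}

\end{document}
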